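\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title[Isolated zeros and links of real complete intersections]
{On isolated zeros of real polynomial maps, homotopy groups of spheres and links of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A real polynomial germ $(\R^m,0)\to(\R^k,0)$ which is submersive along its zero set off the origin induces a map $S^{m-1}\to\R^k$ transverse to $0$. We prove that every transverse map occurs in this way up to deformation, for all $m\ge2$ and $k\ge1$. In particular, every element of $\pi_{m-1}(S^{k-1})$, stable or not, is represented by a polynomial map whose only zero is the origin, and every proper map $\R^m\to\R^k$ is properly homotopic to a polynomial one. We also determine the links of real isolated complete intersection singularities and the non-compact smooth complete intersections in $\R^m$.
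\end{abstract}
\maketitle

\section{Preliminary}
Let $m\ge2$ and $k\ge1$. We write $S\subset\R^m$ for the unit sphere, $S_+=\{u\in S\mid u_m>0\}$ for the upper hemisphere and $e_k=(0,\dots,0,1)\in\R^k$. A smooth map $h:S\to\R^k$ is called \emph{transverse} if $0$ is a regular value. Its zero set $K(h)$ is allowed to be empty. Two transverse maps are \emph{equivalent} if they are joined by a smooth homotopy through transverse maps. The equivalence class determines the isotopy type of the framed submanifold $K(h)$, together with the homotopy class of $h/|h|$ on its complement. For $k\ge2$, the classes with $K(h)=\emptyset$ are just the elements of $\pi_{m-1}(S^{k-1})$. Put
\[
\nu(h)=\min_{u\in S,\ |\lambda|=1}\bigl(|h(u)|^2+|d(\lambda\cdot h)(u)|^2\bigr)^{1/2},
\qquad
\|h\|=\max_S\bigl(|h|^2+|dh|^2\bigr)^{1/2}.
\]
Then $h$ is transverse if and only if $\nu(h)>0$, and
\begin{equation}\label{open}
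\|h'-h\|<\nu(h)\quad\Longrightarrow\quad h'\text{ is transverse and equivalent to }h.
\end{equation}

For a map $f:\R^m\to\R^k$ we put $f_r(u)=f(ru)$, $u\in S$. A polynomial map $f$ with $f(0)=0$ has a \emph{weakly isolated singularity} if $0$ is a regular value of $f$ on a punctured neighborhood of the origin. As small spheres are then transverse to $f^{-1}(0)$ (\S2, \cite{Milnor}), this holds if and only if $f_r$ is transverse for all small $r>0$. The equivalence class of $f_r$ is called the \emph{link map} of $f$, and $K(f_r)$ is called the \emph{link}.

\subsubsection{Seifert manifolds}
Write $h=(P,g)$ with $P:S\to\R^{k-1}$ and $g:S\to\R$, and put
\[
U(h)=\{u\in S\mid P(u)=0,\ g(u)\le0\}.
\]
A transverse map is \emph{adapted} if $P$ is submersive at every point of $U(h)$. In this case $U(h)$ is a compact submanifold of dimension $m-k$ with boundary $K(h)$, and $dP$ is a framing of its normal bundle. We call it the \emph{Seifert manifold} of $h$. Any transverse map is equivalent to an adapted one: subtract a small regular value from $P$. For $k=1$ the map $P$ is absent and every transverse map is adapted.

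\begin{Lemma}\label{PT}
Two adapted maps are equivalent if their Seifert manifolds are isotopic as framed submanifolds of $S$.
\end{Lemma}
\begin{proof}
Let the maps be $h=(P,g)$ and $h'=(P',g')$. After an ambient isotopy, they have the same Seifert manifold $U$, and $dP'=A\,dP$ along $U$, where $A:U\to GL_{k-1}(\R)$ is homotopic to the constant identity matrix. We extend this homotopy over $S$ and replace $P$ by $AP$. Thus we may assume $dP=dP'$ along $U$.

Put $h_s=(P_s,g_s)=(1-s)h+sh'$. The map $P_s$ vanishes on $U$ and is submersive there. The function $g_s$ is negative on $\Int U$, vanishes on $\partial U$ and has negative derivative in the inward direction. By the implicit function theorem and compactness, there is an open neighborhood $\Omega$ of $U$ such that
\[
\{P_s=0,\ g_s\le0\}\cap\Omega=U,\qquad 0\le s\le1.
\]
Take a smooth function $\rho\ge0$ which vanishes near $U$ and is positive outside $\Omega$. For $c\ge0$, adding $c\rho e_k$ to $h$ or $h'$ changes neither the zero set nor the germ along it. For a large $c$, we have $g_s+c\rho>0$ outside $\Omega$ for all $s$. Then $h_s+c\rho e_k$ is a homotopy through transverse maps with zero set $\partial U$.
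\end{proof}

\begin{Lemma}\label{noclosed}
A transverse map $h$ with $K(h)\ne\emptyset$ is equivalent to an adapted map whose Seifert manifold has no closed component.
\end{Lemma}
\begin{proof}
We may assume that $h$ is adapted. Put $U=U(h)$ and $K=K(h)$. Note that $m-k\ge1$. For $k=1$ the assertion follows from the connectedness of $S$.

Let $k=2$ and let $N$ be the union of the closed components of $U$. Take $\rho\ge0$ which is positive on $N$ and vanishes near $U\setminus N$. For a large $c$, the map $h'=h+c\rho e_2$ is adapted and $U(h')=U\setminus N$. Identifying $\R^2$ with $\C$, we have $h'=ah$ for a smooth map $a:S\to\C^*$ which equals $1$ near $K$. As $m\ge3$, the map $a$ is homotopic to $1$. So $h'$ is equivalent to $h$.

Let $k\ge3$. Then $U$ has codimension at least two, so a closed component can be joined to the interior of a component with boundary by an arc which is otherwise disjoint from $U$. We form the framed connected sum along this arc. This is a framed cobordism of $U\setminus K=(h/|h|)^{-1}(-e_k)$ in $S\setminus K$, constant near $K$. By the Pontryagin--Thom construction (\S7, \cite{MilnorTop}), it is induced by a homotopy of $h/|h|$ which is constant near $K$. We multiply this homotopy by $|h|$ and repeat for the other closed components.
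\end{proof}

\subsubsection{Even forms and approximation}
By an \emph{even form} we mean a homogeneous polynomial of even degree on $\R^m$. Multiplication by $|x|^2$ does not change its values on $S$, so finitely many even forms can always be given the same positive degree. By the Weierstrass theorem, even forms are $C^1$-dense among the smooth functions on $S$ which are invariant under $u\mapsto-u$. We use the following two known results.

\begin{Proposition}\label{known}
\begin{enumerate}
\item {\rm(Akbulut--King, Theorem A, \cite{AK3})} A closed smooth submanifold of $\R^n$ can be moved, by an arbitrarily small isotopy, onto the set $X\setminus\Sing X$ of all non-singular points of a real algebraic set $X\subset\R^n$.
\item {\rm(\L ojasiewicz inequality, Corollary 2.6.7, \cite{BCR})} Let $a,b$ be continuous semi-algebraic functions on a compact semi-algebraic set, and assume $a^{-1}(0)\subset b^{-1}(0)$. Then $|b|^q\le C|a|$ for some positive integer $q$ and some $C>0$.
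\end{enumerate}
\end{Proposition}

In (1), the set $\Sing X$ is algebraic and may be non-empty. We will also use that a positive semi-algebraic function of $r$ is bounded below by a power of $r$ as $r\to0$ or $r\to\infty$.

\section{Isolated zeros}
Our problem is to decide which transverse maps are link maps of polynomials. This is the existence half of the classification of real germs up to topological contact equivalence. Costa and Nu\~no-Ballesteros \cite{CN} have shown that a finitely determined germ is equivalent in this sense to a cone over its link data. For the zero set alone, Akbulut and King \cite{AK1} proved that the boundary of a submanifold of $S$ of positive codimension with trivial normal bundle is the link of an isolated singular point of a real algebraic set, and that every classical link comes from a weakly isolated singularity $\R^4\to\R^2$. When the link is empty, the zero set carries no information and the whole problem lies in the homotopy class of the map.

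The search for polynomial representatives of homotopy classes goes back to Baum \cite{Baum} and Wood \cite{Wood}; see \cite{ABH} for a recent survey. Polynomial maps from sphere to sphere do not suffice, since those from $S^n$ to $S^q$ are constant for $n\ge2q$ (\cite{Wood}). There are positive results for continuous rational maps and for regular maps (\cite{Kucharz,Banecki}), but they concern one fixed sphere and do not give germs, because $x/|x|$ is not rational. Likewise, the Weierstrass theorem gives a polynomial representative without zeros on $S$, but in general its zeros inside the ball form a set of dimension $m-k$. One cannot simply ask for homogeneous components, as each of them would be even or odd.

To our knowledge, it has not been known whether every homotopy class occurs at an isolated zero. We prove this in the present section. Non-empty links are treated in \S3, and the two cases together give Theorem \ref{main}. In both cases all components but the last are even forms. Thus each piece of their zero set has an unwanted antipodal copy, and an odd term in the last component is used to discard that copy.

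\subsection{Closed Seifert manifolds}
\begin{Lemma}\label{closed}
Let $k\ge2$ and let $N\subset S_+$ be a non-empty closed framed submanifold of codimension $k-1$. After a small isotopy of the framed manifold $N$, there are even forms $P=(P_1,\dots,P_{k-1})$, $\beta\ge0$ and $\sigma\ge0$ of the same degree with the following properties on $S$.
\begin{enumerate}
\item $P$ vanishes on $N$, and $dP$ is the framing of $N$.
\item $\beta=0$ and $\sigma>0$ on $N$.
\item $\sigma\le\beta$ on $T:=\{P=0\}\setminus(N\cup-N)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Identify $S_+$ with $\R^{m-1}=\{x_m=1\}$ by the central projection. By Proposition \ref{known}(1), we may assume $N=X\setminus\Sing X$ for an algebraic set $X$. Take generators of the ideal of $X$ and homogenize them with $x_m$, to a common even degree which exceeds all their degrees. We obtain even forms $p=(p_1,\dots,p_l)$ whose common zero set on $S$ is $X\cup-X\cup E$, where $E=\{u_m=0\}$. Put $\beta=\sum p_i^2$. The same procedure for $\Sing X$ gives an even form $\sigma_0\ge0$ whose zero set on $S$ is $\Sing X\cup-\Sing X\cup E$.

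The differentials $dp_i$ span the conormal bundle of $N$. So the given framing is $B\,dp$ for a smooth $(k-1)\times l$ matrix $B$ on $N$. Extend $B$ to an even smooth matrix on $S$, approximate it by a matrix $B'$ of even forms of the same degree, and put $P=B'p$. Along $N$ we have $P=0$ and $dP=B'dp$. This is a framing close to the given one, which gives (1).

Since $P$ is submersive along $N$ and $N$ has codimension $k-1$, the set $N\cup-N$ is open in $\{P=0\}$. Hence $T$ is compact and semi-algebraic. A zero of $\beta$ on $T$ lies in $\Sing X\cup-\Sing X\cup E$, so it is a zero of $\sigma_0$. By Proposition \ref{known}(2), $\sigma=\sigma_0^q/C$ satisfies (3) for suitable $q,C$. It also satisfies (2). Finally we equalize the degrees by powers of $|x|^2$.
\end{proof}

\subsection{Realization of homotopy classes}
\begin{Theorem}\label{zero}
Let $m,k\ge2$ and $\alpha\in\pi_{m-1}(S^{k-1})$. There is a proper polynomial map $f:\R^m\to\R^k$ with $f^{-1}(0)=\{0\}$ such that $f/|f|$ represents $\alpha$ on every sphere centered at the origin.
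\end{Theorem}
\begin{proof}
Represent $\alpha$ by an adapted map $h$ without zeros. Then $N=U(h)$ is closed. If $N$ is empty, then $\alpha=0$ and we take $f=|x|^2e_k$. Otherwise we move $N$ into $S_+$ by an isotopy and apply Lemma \ref{closed}. Let $D$ be the common degree, take $0<\eps\le\min_N(u_m\sigma)$ and put
\begin{equation}\label{formula0}
f(x)=\Bigl(P(x),\ (1+|x|^2)^2\beta(x)-(1+|x|^2)\,x_m\sigma(x)+\eps|x|^{D+2}\Bigr).
\end{equation}
At $x=ru$ with $r>0$, the last component equals
\[
r^D(1+r^2)^2g_s(u),\qquad g_s=\beta-s\,u_m\sigma+\eps s^2,\qquad s=\frac r{1+r^2}\le\frac12.
\]
We examine the sign of $g_s$ on the three parts of $\{P=0\}\subset S$:
\[
\begin{array}{ll}
g_s\ge(1-s)\beta+\eps s^2>0&\text{on }T,\\[2pt]
g_s=s|u_m|\sigma+\eps s^2>0&\text{on }-N,\\[2pt]
g_s=s(\eps s-u_m\sigma)<0&\text{on }N.
\end{array}
\]
Thus for every $r>0$ the map $f_r$ has no zero, and it is adapted with framed Seifert manifold $N$. It represents $\alpha$ by Lemma \ref{PT}. The function $r\mapsto\min_S|f_r|$ is positive and semi-algebraic, so $f$ becomes proper after multiplication by a power of $1+|x|^2$.
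\end{proof}

Restriction to a large sphere identifies the proper homotopy classes of proper maps $\R^m\to\R^k$ with the homotopy classes of maps $S^{m-1}\to S^{k-1}$ (\cite{Rot}). For $k=1$ the two classes are represented by $\pm|x|^2$. Hence we obtain:

\begin{Corollary}
Every proper continuous map $\R^m\to\R^k$ is properly homotopic to a proper polynomial map.
\end{Corollary}

\begin{Example}
Let $m=4$, $k=3$ and $\ell\ge1$. Put $p=x_1^2+x_2^2-x_4^2+ix_3x_4$ and consider the map to $\C\times\R$ given by
\[
f=\Bigl((x_1+ix_2)^\ell p,\ (1+|x|^2)^2|p|^2-(1+|x|^2)x_4^5+\tfrac18|x|^6\Bigr).
\]
Here $N=\{p=0\}\cap S_+$ is a round circle whose framing is twisted $\ell$ times. We have $T=\{u_1=u_2=0\}$, and $\sigma=u_4^4\le|p|^2=\beta$ on $T$. So the origin is the only zero of $f$, and its Hopf invariant is $\pm\ell$.
\end{Example}

\section{Non-empty links}
A Seifert manifold with boundary is not a component of an algebraic set. We will obtain it instead as a thin neighborhood of an algebraic set. Here we follow an idea of Akbulut and King \cite{AK2,AK1}: after finitely many balls are removed, a manifold with boundary has a spine made of closed hypersurfaces in general position. We prove the version that we need. The balls are then absorbed by piercing holes in the spine, which can be done without changing the Seifert manifold.

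\subsection{Cutting a manifold into balls}
Let $U$ be a compact smooth manifold of dimension $d\ge1$ with $\partial U\ne\emptyset$, equipped with a Riemannian metric. For a finite system $\phi=(\phi_v)_{v\in V}$ of smooth functions on $U$ and a subset $I\subset V$, put
\[
\beta=\prod_{v\in V}\phi_v^2,\qquad
H_I=\{\phi_v>0\text{ for }v\in I,\ \ \phi_v<0\text{ for }v\notin I\}.
\]

\begin{Definition}
The system $\phi$ is \emph{cellular} if the following conditions hold.
\begin{enumerate}
\item[(C1)] $\partial U\subset H_\emptyset$.
\item[(C2)] On $\{\beta>0\}$ we have $|d\beta|/\beta\to\infty$ as $\beta\to0$.
\item[(C3)] For any smooth function $w>0$ and all sufficiently small $r>0$, the set $\{\beta\ge rw\}$ meets $H_\emptyset$ in a smooth closed collar of $\partial U$, and it meets each other non-empty $H_I$ in a smooth closed $d$-ball.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{cells}
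For a suitable finite set $V$, there is a non-empty $C^1$-open set of cellular systems.
\end{Lemma}
\begin{proof}
Take the barycentric subdivision of a smooth triangulation of $U$ (\cite{Munkres}). Then a simplex whose vertices lie in $\partial U$ is contained in $\partial U$. Let $V$ be the set of interior vertices and let $\lambda_v$, $v\in V$, be their barycentric coordinates. Put $c=1/(2d+2)$ and $\delta=c/2$. Put $\eps_{I,v}=1$ for $v\in I$ and $\eps_{I,v}=-1$ for $v\notin I$, and consider the compact sets
\[
Q_I=\{\eps_{I,v}(\lambda_v-c)\ge-\delta\ \text{ for all }v\in V\}.
\]
We only consider those $I$ for which $Q_I\neq\emptyset$.

\smallskip
\emph{Step 1: a vector field $\xi_I$ near $Q_I$.}
Let $I\ne\emptyset$. Then $I$ spans a simplex, and $Q_I$ lies in its open star $O_I=\{\lambda_v>0,\ v\in I\}$. Let $b_I$ be the barycenter of this simplex. We define $\xi_I(x)=b_I-x$ on $O_I$, using the affine structure of each simplex.

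Let $I=\emptyset$ and put $\mu=\sum_{v\in V}\lambda_v$. We have $\mu\le3/4$ on $Q_\emptyset$. On $O_\emptyset=\{\mu<1\}$, let $y(x)\in\partial U$ be the point obtained by deleting the barycentric coordinates of the interior vertices and rescaling the others. We define $\xi_\emptyset(x)=y(x)-x$.

In both cases $\xi_I(x)$ is tangent to the smallest simplex containing $x$. So $\xi_I$ is a well-defined continuous and piecewise smooth vector field on $O_I$, and it is locally Lipschitz. Its trajectories are segments which converge exponentially to $b_I$ or to $\partial U$. We have $\xi_I\lambda_v=1/|I|-\lambda_v$ for $v\in I$ and $\xi_I\lambda_v=-\lambda_v$ for $v\notin I$. As $1/|I|\ge2c$, this gives
\begin{equation}\label{slope}
\eps_{I,v}\,\xi_I\lambda_v\ge\delta\qquad\text{on }O_I\cap\{|\lambda_v-c|<\delta\}.
\end{equation}

In a smooth chart $z$ centered at $b_I$, we have $\xi_I=-z+O(|z|^2)$ on each simplex. Hence $\xi_I$ enters any small round ball $B_I$ about $b_I$ transversely.

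For $I=\emptyset$, let $\varrho\ge0$ be a collar coordinate of $\partial U$. On a simplex which meets $\partial U$ we can write $\varrho=\sum a_v\lambda_v$, where $v$ runs over its interior vertices and the $a_v$ are smooth. At a point $y$ of the boundary face, $a_v(y)$ is the derivative of $\varrho$ in the direction $v-y$. This direction is not tangent to $\partial U$, because the differential of a smooth triangulation is injective on the star of $y$ (\S8, \cite{Munkres}). So $a_v(y)>0$, and $\xi_\emptyset\varrho=-\varrho+O(\varrho^2)$. Hence $\xi_\emptyset$ enters any thin collar $B_\emptyset=\{\varrho\le\text{const}\}$ transversely.

We fix each $B_I$ so small that $\eps_{I,v}(\lambda_v-c)>\delta$ on it for all $v$.

\smallskip
\emph{Step 2: smoothing.}
Mollify the Lipschitz functions $\lambda_v-c$ in charts and patch them by a partition of unity. Since the $\xi_I$ are continuous, it follows from \eqref{slope} that we get smooth functions $\phi_v$ satisfying
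\begin{equation}\label{smooth}
\begin{cases}
|\phi_v-(\lambda_v-c)|<\delta/2&\text{on }U,\\
\eps_{I,v}\,\xi_I\phi_v>0&\text{on }Q_I\cap\{|\lambda_v-c|\le\delta/2\}.
\end{cases}
\end{equation}
These conditions are $C^1$-open. We show that they imply (C1)--(C3).

\smallskip
\emph{Step 3: verification.}
The first line of \eqref{smooth} gives $B_I\subset H_I\subset Q_I$, and in particular (C1). On $H_I$ we have
\[
\xi_I\log\beta=2\sum_{v\in V}\frac{\xi_I\phi_v}{\phi_v}.
\]
By \eqref{smooth}, each summand is bounded below on $H_I$ and tends to $+\infty$ when $\phi_v\to0$. So $\xi_I\log\beta\to+\infty$ as $\beta\to0$. This proves (C2).

Let $w>0$ and put $C_I=H_I\cap\{\beta\ge rw\}$. For small $r$ we have $\xi_I\log(\beta/w)>0$ on $H_I\cap\{\beta=rw\}$. Thus $C_I$ is a compact smooth neighborhood of $B_I$, and $\xi_I$ enters it transversely along its frontier. Every trajectory starting in $C_I$ reaches the interior of $B_I$ within a bounded time. These properties persist for a smooth vector field $C^0$-close to $\xi_I$, by Gronwall's inequality. The flow of such a field identifies the closure of $C_I\setminus B_I$ with the product of the frontier of $B_I$ and an interval. This proves (C3).
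\end{proof}

\subsection{Piercing the spine}
\begin{Lemma}\label{pierce}
Assume that $U$ has no closed component. Let $\phi$ be a cellular system such that $0$ is a regular value of each $\phi_v$ and the hypersurfaces $\{\phi_v=0\}$ are in general position. Then there is a finite set $\Pi\subset\Int U$ with the following property. Let $\tau\ge0$ be any smooth function which vanishes exactly on $\Pi$ and has non-degenerate minima there. Then for all small $r>0$, the function
\[
g_r=\beta-r\tau+r^2
\]
has $0$ as a regular value, and $\{g_r\ge0\}$ is a closed collar of $\partial U$.
\end{Lemma}
\begin{proof}
Consider the graph whose vertices are the non-empty sets $H_I$. Two vertices are joined if the two sets lie on opposite sides of a point which belongs to exactly one hypersurface. Any point of $H_I$ can be joined to $\partial U$ by a path which is transverse to the hypersurfaces and misses their intersections. So the graph is connected. Choose a spanning tree, choose one such point for each of its edges, and let $\Pi$ be the set of these points.

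Put $G_r=\beta/r-\tau$, so that $g_r=r(G_r+r)$. We first determine the critical points of $G_r$ with small values.

Near $p\in\Pi$, take coordinates $(z,y)\in\R^{d-1}\times\R$ centered at $p$ with $y=\prod\phi_v$. Then $G_r=y^2/r-\tau$. On a small open neighborhood $W_p$ which is independent of $r$, the equation $\partial\tau/\partial z=0$ defines a smooth curve $z=z(y)$ through $p$. On this curve the remaining equation reads $2y=r\,\partial\tau/\partial y=O(r|y|)$. So for small $r$, the only critical point in $W_p$ is $p$. The Hessian at $p$ is negative definite on $\{y=0\}$ and positive on the $y$-axis. Thus $p$ is a non-degenerate critical point of $-G_r$ of index $1$, with value $0$.

Fix $\eps>0$ such that $\tau\ge2\eps$ outside $\bigcup W_p$. At a critical point outside $\bigcup W_p$ with $|G_r|\le\eps$, we would have
\[
r\eps\le\beta\le r(\max\tau+\eps),\qquad
\frac{|d\beta|}{\beta}=\frac{r|d\tau|}{\beta}\le\frac{\max|d\tau|}{\eps}.
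\]
For small $r$ this contradicts (C2). We also have $G_r>\eps$ on $\partial U$ for small $r$, by (C1).

Now let $r<\eps$ be small. Then $-r$ is a regular value of $G_r$. By Morse theory, $\{g_r\ge0\}=\{G_r\ge-r\}$ is obtained from
\[
\{G_r\ge\eps\}=\{\beta\ge r(\tau+\eps)\}
\]
by attaching one $1$-handle for each $p\in\Pi$. By (C3), the latter set consists of a collar in $H_\emptyset$ and one ball in each other non-empty $H_I$. Since $\beta>0$ on $\{G_r>0\}$, the handle at $p$ joins the pieces contained in the two sets $H_I$ adjacent to $p$. Thus the handles are arranged along our tree, which we regard as rooted at the collar. A ball which is a leaf cancels with its handle. Removing leaves one after another, we see that $\{g_r\ge0\}$ is diffeomorphic to the collar, relative to $\partial U$.
\end{proof}

\subsection{Realization theorem}
\begin{Proposition}\label{bounded}
Let $U\subset S$ be a non-empty compact framed submanifold of codimension $k-1$ without closed components. There are even forms $P=(P_1,\dots,P_{k-1})$, $\beta$, $\sigma$ of the same degree $D$ such that the map
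\begin{equation}\label{formula1}
f(x)=\bigl(P(x),\ \beta(x)-x_m\sigma(x)+|x|^{D+2}\bigr)
\end{equation}
has the following property. For all small $r>0$, the map $f_r$ is adapted and $U(f_r)$ is isotopic to $U$ as a framed submanifold.
\end{Proposition}
\begin{proof}
As $U\ne S$, we may assume $U\subset S_+$. Enlarge $U$ by an outer collar to an open framed submanifold $U'$. The framing gives a tubular neighborhood of $U'$ with normal coordinates in $\R^{k-1}$. Take an even smooth map $S\to\R^{k-1}$ which agrees with these coordinates near $U$, and let $P$ be a $C^1$-approximation by even forms. Near $U$, the set $Z=\{u\in S\mid P(u)=0\}$ is the graph of a small normal section over $U'$. So after a framed isotopy we may assume that $U\subset Z$ and that $dP$ is the framing of $U$. Then $\Int U$ is open in $Z$, and
\[
Z'=Z\setminus(\Int U\cup-\Int U)
\]
is compact. (For $k=1$ we have $Z=S$.)

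Take a system in the open set of Lemma \ref{cells}. Its members are negative on $\partial U$, so they extend to even smooth functions on $S$ which are negative on $Z'$. Approximate them by even forms and subtract generic small constants on $S$. We obtain even forms $\phi_v$ which are negative on $Z'$ and whose restrictions to $U$ satisfy the assumptions of Lemma \ref{pierce}. Let $\Pi$ be the set given by that lemma and put
\[
\beta=\prod_{v\in V}\phi_v^2,\qquad
\sigma=\prod_{p\in\Pi}\bigl(|x|^2-\langle x,p\rangle^2\bigr).
\]
We equalize the degrees and define $f$ by \eqref{formula1}. Then
\[
f_r=r^D(P,g_r),\qquad g_r=\beta-r\tau+r^2,\qquad \tau=u_m\sigma.
\]
On $-U$ we have $\tau\le0$, so $g_r>0$. On $Z'$ the function $\beta$ has a positive minimum, so $g_r>0$ for small $r$. On $U$, the function $\tau$ is non-negative, vanishes exactly on $\Pi$ and has non-degenerate minima there. By Lemma \ref{pierce}, $f_r$ is adapted and $U(f_r)$ is $U$ with an open collar removed. Its framing is the restriction of $r^DdP$. Shrinking $U$ along the collar gives the required isotopy.
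\end{proof}

\begin{Theorem}\label{main}
Let $m\ge2$ and $k\ge1$. Every transverse map $h:S^{m-1}\to\R^k$ is equivalent to the link map of a polynomial map $f:(\R^m,0)\to(\R^k,0)$ with a weakly isolated singularity. Moreover $f$ can be chosen so that $0$ is a regular value of its complexification on $\C^m\setminus\{0\}$.
\end{Theorem}
\begin{proof}
Case 1. Assume that $K(h)=\emptyset$. For $k=1$ we take $\pm|x|^2$, and for $k\ge2$ we use Theorem \ref{zero}.

Case 2. Assume that $K(h)\ne\emptyset$. By Lemma \ref{noclosed}, we may assume that $h$ is adapted and that $U(h)$ has no closed component. Then Proposition \ref{bounded} and Lemma \ref{PT} give the first assertion.

For the last assertion, note that $\nu(f_r)$ is semi-algebraic in $r$ and positive for small $r$. So $\nu(f_r)\ge r^{q-1}$ for some integer $q\ge1$ and all small $r$. For a $k\times m$ matrix $A$, put
\[
f^A(x)=f(x)+A\,{}^t(x_1^q,\dots,x_m^q).
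\]
If $A$ is real, then $\|f^A_r-f_r\|=O(r^q)$, so $f^A$ has the same link map as $f$ by \eqref{open}. For each $x\in\C^m\setminus\{0\}$, the map $A\mapsto f^A(x)$ on complex matrices is a submersion. By the parametric transversality theorem, the complex matrices $A$ for which $0$ is not a regular value on $\C^m\setminus\{0\}$ form a set of measure zero. This set is constructible, so it lies in a proper algebraic subset. We choose a real $A$ outside this subset.
\end{proof}

\begin{Remark}
The theorem controls the critical points of $f$ only along $f^{-1}(0)$. If $h/|h|$ is a fibration, the map $f/|f|$ is homotopic to it after an isotopy of the sphere, but it need not be a fibration. We make no claim on Milnor's problem of realizing fibered links by isolated critical points (\S11, \cite{Milnor}).
\end{Remark}

\section{Some applications}
\subsection{Links of real complete intersections}
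For $k\le m$, the last assertion of Theorem \ref{main} says that $f$ defines a real form of a complex isolated complete intersection singularity. We call such a germ a \emph{real ICIS}.

\begin{Corollary}
A non-empty closed submanifold $K\subset S^{m-1}$ of codimension $k$ is isotopic to the link of a real ICIS if and only if it bounds a compact submanifold of $S^{m-1}$ with trivial normal bundle. A non-empty closed manifold is diffeomorphic to the link of a real ICIS if and only if it bounds a compact parallelizable manifold.
\end{Corollary}
\begin{proof}
A link is isotopic to the boundary of the Seifert manifold of an adapted map. Conversely, if $K=\partial U$ with $U$ framed, we discard the closed components of $U$ and apply Proposition \ref{bounded} and Theorem \ref{main}. For the second assertion, recall that a compact manifold without closed components is parallelizable if and only if it embeds in a sphere with trivial normal bundle.
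\end{proof}

\subsection{Non-compact complete intersections}
Seifert \cite{Seifert} showed that a closed smooth hypersurface of $\R^m$ is isotopic to a non-singular algebraic set. Calcut and King \cite{CK} proved the analogous statement for the interior of a compact hypersurface properly embedded in the closed unit ball $D^m$. We extend their result to complete intersections of any codimension.

\begin{Theorem}\label{global}
Let $H:D^m\to\R^k$ be a smooth map such that $0$ is a regular value of both $H$ and $H|_S$. Then there are a polynomial map $F:\R^m\to\R^k$ with regular value $0$ and a diffeomorphism of pairs
\[
(\R^m,F^{-1}(0))\cong(\Int D^m,\ H^{-1}(0)\cap\Int D^m).
\]
\end{Theorem}
\begin{proof}
Take $f$ for $H|_S$ as in Theorem \ref{main}. For $e\ge\deg f$, the map $G(x)=|x|^{2e}f(x/|x|^2)$ is polynomial, and $G_R=R^{2e}f_{1/R}$. So $G_R$ is equivalent to $H|_S$ for all large $R$. We can therefore extend $H$ to a smooth map $\widetilde H:\R^m\to\R^k$ such that $\widetilde H_R$ is transverse for all $R\ge1$ and $\widetilde H=G$ outside a ball. There are $c>0$ and a positive integer $a$ with
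\[
\nu(\widetilde H_R)\ge c\,(1+R^2)^{-a},\qquad R\ge1.
\]

The map $L=(1+|x|^2)^a(\widetilde H-G)$ has compact support. Regard it as a smooth map on $S^m=\R^m\cup\{\infty\}$ by the stereographic projection, and let $L'$ be a $C^1$-approximation by a polynomial map on $S^m\subset\R^{m+1}$. On $\R^m$, the map $L'$ is rational and its denominator is a power of $1+|x|^2$. Put
\[
F'=G+(1+|x|^2)^{-a}L'=\widetilde H+(1+|x|^2)^{-a}(L'-L).
\]
The maps $S\to S^m$, $u\mapsto Ru$, do not increase lengths. So for a close approximation we have $\|(L'-L)_R\|<c$ for all $R$. By \eqref{open}, $F'_R$ is transverse for all $R\ge1$.

Also $F'$ is $C^1$-close to $H$ on $D^m$. Hence $0$ is a regular value of $F'$, and $(D^m,F'^{-1}(0)\cap D^m)$ is diffeomorphic to $(D^m,H^{-1}(0))$. By Ehresmann's theorem for the function $|x|$, the pair $(\R^m,F'^{-1}(0))$ is obtained from it by adding an open collar. We get $F$ by clearing the denominator of $F'$.
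\end{proof}

\begin{Corollary}
A connected non-compact smooth manifold is diffeomorphic to a regular fiber of a polynomial map between Euclidean spaces if and only if it is the interior of a compact parallelizable manifold.
\end{Corollary}
\begin{proof}
A regular fiber is transverse to all large spheres and has a trivial normal bundle. This gives the necessity.

Conversely, let $W$ be a compact connected parallelizable manifold with non-empty boundary. Embed it in a sphere $S$ of large dimension with trivial normal bundle. By Proposition \ref{bounded}, there is an adapted map $h=(P,g)$ with $U(h)\cong W$, and we rescale it so that $g>-1/2$. Take a smooth function $\chi:[0,1]\to[0,1]$ which vanishes near $0$ and equals $1$ on $[1/2,1]$. Put
\[
H(\rho u)=\chi(\rho)h(u)+(1-\rho^2)e_k,\qquad 0\le\rho\le1,\ u\in S.
\]
Then $H|_S=h$, and $H^{-1}(0)$ is the graph $\rho=\sqrt{1+g(u)}$ over $U(h)$. The map $H$ is submersive along this graph, so Theorem \ref{global} applies.
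\end{proof}

\end{document}
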